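\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pointwise differentiability for symmetric Markov processes]{Maximal inequalities and pointwise differentiability for symmetric Markov processes via obstacle problems}
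\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study functions of finite energy along the paths of a symmetric Markov process that starts from a single point. For every such function we construct a measure, of mass at most three times the energy, whose additive functional controls the increments of the function from quasi every starting point and up to every stopping time. From this we obtain Calder\'on's maximal theorem, with universal constants and with weak type bounds at $p=1$ and $p=2$, for all regular Dirichlet forms. We also prove a theorem of Rademacher type: from almost every starting point the rescaled increments converge to a Brownian motion, and the carr\'e du champ is the pointwise limit of the local variances. No volume doubling, Poincar\'e inequality or curvature bound is assumed, and jumps, killing and singular energy measures are allowed.
\end{abstract}

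\maketitle
\tableofcontents

\section{Introduction}

Finite energy is an \emph{integral} condition, but in Euclidean space it has strong \emph{pointwise} consequences. A Sobolev function is differentiable in mean at almost every point \cite{CZ61}, and its mean difference quotients are bounded, at all scales simultaneously, by a maximal function whose size is controlled by the Sobolev norm \cite{Ca72}. In terms of a Brownian motion $X$, this says that for almost every starting point $x$ the increment $f(X_t)-f(x)$ is at most of order $\sqrt t$ for all $t$, and is asymptotically Gaussian as $t\downarrow0$.

In this form both statements make sense for every symmetric Markov process, and their averaged versions are classical. By \emph{Fukushima's decomposition} \cite{FOT11}, the increment is the sum of a martingale and a remainder of zero energy, and the \emph{forward--backward decomposition} of Lyons and Zheng \cite{LZ88} bounds its supremum by the energy. The size estimates in both methods, however, concern the process started from its reversible measure. From a fixed point, time reversal produces a drift involving the logarithmic gradient of the heat kernel, about which nothing is known in general.

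Pointwise results are available under additional structure.
\begin{enumerate}[label=(\roman*)]
\item On doubling spaces with a Poincar\'e inequality, the maximal estimate follows by chaining balls \cite{HK00}, and differentiability is Cheeger's theorem \cite{Ch99}. Gaussian heat kernel bounds \cite{St96} relate averages over balls to the diffusion.
\item A lower curvature bound gives a Poincar\'e inequality for each transition probability \cite{BGL14}. Dimension-free pointwise estimates for Sobolev functions in this setting are proved in \cite{ABT18}.
\item On certain finitely ramified fractals, Hino \cite{Hi10} differentiates functions of finite energy by using the cell structure.
\end{enumerate}
As far as we know, it has been open whether the two Euclidean theorems hold without any such hypothesis. The purpose of this paper is to prove that they do: symmetry of the process is enough.

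\medskip\noindent\textbf{Guiding ideas.}
For a martingale, the quadratic variation controls the increments from every starting point. This is false for $f(X)$, because a drift can carry the process a long way along a small gradient. We show that the failure is repaired by adding a measure of comparable mass to the energy measure of $f$.

For each amplitude $r$, a two-sided obstacle problem produces a function $v$ with $|f-v|\le r$ whose generator is a measure. We need two facts about $v$. First, the reactions of the obstacles, weighted by $r$, have summable masses along a geometric sequence of amplitudes. This is an analogue of the capacitary inequality of Maz'ya \cite{Ma11}. Second, the energy measure of $v$ is bounded by that of $f$, up to summable errors and up to the generator of a function of size $r^2$. The latter term is harmless, since its expected integral along the path is of order $r^2$ wherever the process starts.

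\smallskip
We now fix the setting and state the results. Section~\ref{sec:FI} contains the two analytic estimates. In Section~\ref{sec:proc} we transfer them to the process and prove the main theorems. Section~\ref{sec:ex} treats two examples.

\subsection{Setting}
Let $\cS$ be a locally compact separable metric space, $m$ a Radon measure of full support, and $(\cE,\cF)$ a regular symmetric Dirichlet form on $L^2(m)$ with generator $L$. We write $\cE(f)=\cE(f,f)$, $\cE_1(f)=\cE(f)+\|f\|_2^2$ and $\cF_b=\cF\cap L^\infty(m)$. The space $\cF$ carries the Hilbert norm $\cE_1^{1/2}$. Let $(X,\PP_x)$ be the associated Hunt process and $P_t$ its transition kernel. Functions vanish at the cemetery, and elements of $\cF$ are taken quasi continuous. The abbreviation q.e.\ means outside a set of zero capacity. A finite measure is \emph{smooth} if it charges no such set. The letters $c,C$ denote positive universal constants.

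We use the following facts from \cite[Chapter~5]{FOT11}.
\begin{enumerate}[label=(F\arabic*)]
\item Each smooth measure $\nu$ corresponds to a positive continuous additive functional $A^\nu$. The correspondence is additive and order preserving, $A^{gm}_t=\int_0^tg(X_s)\dd s$, and $\int\E_x[A^\nu_t]\,m(\mathrm dx)\le t\,\nu(\cS)$.
\item For $f\in\cF$ and q.e.\ $x$ one has, $\PP_x$-almost surely,
\[
f(X_t)-f(X_0)=M^f_t+N^f_t .
\]
Here $M^f$ is a square integrable martingale, $N^f$ is continuous, and both are linear in $f$. Moreover $\langle M^f\rangle=A^{\mu_f}$, where the \emph{energy measure} $\mu_f$ is smooth and $\mu_f(\cS)\le2\cE(f)$. For $f,\varphi\in\cF_b$,
\begin{equation}\label{eq:energy}
\int\varphi\dd\mu_f=2\cE(f\varphi,f)-\cE(f^2,\varphi).
\end{equation}
\item Call $\alpha$ \emph{admissible} if $\alpha=\rho+gm$ with $\rho$ a finite signed smooth measure and $g\in L^2\cap L^\infty$. If $f\in\cF$ and $\cE(f,\varphi)=\int\varphi\dd\alpha$ for all $\varphi\in\cF_b$ with $\alpha$ admissible, then $N^f=-A^\alpha$, where $A^\alpha=A^{\alpha^+}-A^{\alpha^-}$; see \cite[Theorem~5.4.2]{FOT11}.
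\end{enumerate}
The polarized measures $\mu_{f,g}$ satisfy the Cauchy--Schwarz inequality. Adding two polarized copies of \eqref{eq:energy} gives the product rule
\begin{equation}\label{eq:product}
2\cE(f,w\varphi)=\int\varphi\dd\mu_{f,w}+\int w\dd\mu_{f,\varphi},
\qquad w,\varphi\in\cF_b ,
\end{equation}
first for $f\in\cF_b$ and then, by continuity, for all $f\in\cF$.

Let $M^{f,c}$ be the continuous part of $M^f$, and let $\mu^c_{f,g}$ be the signed measure that corresponds to $\langle M^{f,c},M^{g,c}\rangle$. We denote by $\gamma_f$ and $\gamma^c_{f,g}$ the densities, with respect to $m$, of the absolutely continuous parts of $\mu_f$ and $\mu^c_{f,g}$.

\subsection{Main results}
The first theorem is an inequality of Burkholder--Davis--Gundy type for $f(X)$, a process which in general is not a semimartingale.

\begin{thm}[Domination]\label{thm:dom}
For every $f\in\cF$ and $\varepsilon>0$ there is a smooth measure $\nu\ge\mu_f$ with $\nu(\cS)\le3\,\cE(f)$ such that, for q.e.\ $x$ and every finite stopping time $T$,
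\begin{equation}\label{eq:dom}
\E_x\Big[\sup_{s\le T}|f(X_s)-f(x)|^2\Big]\;\le\;C_0\,\E_x\big[A^\nu_T+\varepsilon T\big],
\qquad C_0=10^6 .
\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}[label=(\roman*)]
\item One cannot take for $\nu$ a universal multiple of $\mu_f$. On the $3$-regular tree let $f(x)=(n-|x|)_+$, start at the root, and stop at distance $n$. The left-hand side of \eqref{eq:dom} equals $n^2$, while $\E_x[A^{\mu_f}_T]$ and $\E_x[T]$ are of order $n$.
\item The term $\varepsilon T$ comes from making the obstacle problems below coercive. The bound on $\nu(\cS)$ does not depend on $\varepsilon$, so this term has no effect on the applications.
\end{enumerate}
\end{rem}

\begin{defn}[Calder\'on maximal functions]
For $f\in\cF$ set
\begin{align*}
\cN_2f(x)&=\sup_{t>0}\Big(\frac1t\,\E_x\Big[\sup_{s\le t}|f(X_s)-f(x)|^2\Big]\Big)^{1/2},\\
\cN_1f(x)&=\sup_{t>0}\;t^{-3/2}\int_0^t\E_x\big[|f(X_s)-f(x)|\big]\dd s .
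\end{align*}
\end{defn}

Both are sublinear, and $\cN_1f\le\cN_2f$. The definition of $\cN_1f$ makes sense for every Borel function, and up to null sets it depends only on the $m$-equivalence class of $f$.

\begin{thm}[Maximal inequalities]\label{thm:max}
For all $f\in\cF$, $\lambda>0$ and $1<p<2$,
\begin{align}
m[\cN_2f>\lambda]&\le C\lambda^{-2}\,\cE(f),\label{eq:w22}\\
m[\cN_1f>\lambda]&\le C\lambda^{-1}\,\|(-L)^{1/2}f\|_1,\label{eq:w11}\\
\|\cN_1f\|_p&\le C_p\,\|(-L)^{1/2}f\|_p,\label{eq:spp}
\end{align}
where $C$ is universal and $C_p$ depends only on $p$.
\end{thm}

\begin{thm}[Differentiability]\label{thm:diff}
Let $f,f_1,\dots,f_n\in\cF$. For $m$-almost every $x$ the following hold as $t\downarrow0$.
\begin{enumerate}[label=(\roman*)]
\item The zero energy part is negligible: $\E_x[\sup_{s\le t}|N^f_s|^2]=o(t)$.
\item The local variances converge: $t^{-1}\big(P_t(f^2)(x)-(P_tf(x))^2\big)\to\gamma_f(x)$.
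\item Under $\PP_x$, the process $s\mapsto t^{-1/2}\big(f_i(X_{ts})-f_i(x)\big)_{i\le n}$ converges in law, in the Skorokhod topology, to a Brownian motion with covariance matrix $(\gamma^c_{f_i,f_j}(x))_{i,j\le n}$.
\end{enumerate}
\end{thm}

In particular, $\mu_f$ is singular with respect to $m$ if and only if the variance of $f(X_t)$ is $o(t)$ from almost every starting point. The bounds for $p<2$ extend differentiability to functions of infinite energy.

\begin{cor}\label{cor:bessel}
Let $1\le p\le2$, $g\in L^p(m)$, and let $f$ be a Borel version of $(1-L)^{-1/2}g$. For $m$-almost every $x$ there is $\sigma(x)\ge0$ such that, under $\PP_x$ and as $t\downarrow0$, the path $s\mapsto t^{-1/2}(f(X_{ts})-f(x))$ converges in law in $L^1[0,1]$ to $\sigma(x)$ times a standard Brownian motion.
\end{cor}

We close this subsection with a comparison to earlier work.

Stein's maximal theory \cite{St70} holds in the same generality. It concerns linear expressions such as $P_tf-f$, in which increments of opposite sign cancel. The functions $\cN_1f$ and $\cN_2f$ allow no such cancellation, and they dominate the gradient. Indeed, Theorem~\ref{thm:diff}\,(iii) and Fatou's lemma give $(\gamma^c_{f,f})^{1/2}\le C\,\cN_1f$, which on a Riemannian manifold reads $|\nabla f|\le C\,\cN_1f$.

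Thus \eqref{eq:w11} is a maximal strengthening of the weak type $(1,1)$ bound for the Riesz transform on arbitrary complete manifolds, a problem that goes back to Coulhon and Duong \cite{CD03}. We do not claim the Riesz transform bound as new. To our knowledge it was obtained recently, with a dimension-free constant on $\R^n$ in \cite{OSS26} and on manifolds in \cite{CJLL26}. These works replace the Calder\'on--Zygmund decomposition by an obstacle problem for $(-L)^{1/2}$. We use that idea, with a full proof, to pass from \eqref{eq:w22} to \eqref{eq:w11}.

The step from deterministic values of a clock to general stopping times is Burkholder's good-$\lambda$ method \cite{Bu73}. A time change by an integrable weight was used by Ba and Mathieu \cite{BM15} to restore a Sobolev inequality for diffusions in a degenerate periodic potential. Their weight is built from the Euclidean maximal function.

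\subsection{Degenerate diffusions and the comb}
Let $a$ be a locally integrable field of symmetric nonnegative definite matrices on $\R^n$. Suppose that $\int\nabla f\cdot a\nabla f\dd x$ is closable on $C_c^\infty(\R^n)\subset L^2(\mathrm dx)$, and let $X$ be the diffusion of its closure. The next result says that the coefficients can be frozen at almost every point, with no ellipticity or regularity.

\begin{cor}\label{cor:degenerate}
For Lebesgue almost every $x$, under $\PP_x$ and as $t\downarrow0$, the process $s\mapsto t^{-1/2}(X_{ts}-x)$ converges in law on bounded time intervals to a Brownian motion with covariance matrix $2a(x)$.
\end{cor}

The second example shows that the weak type bound at $p=2$ cannot be improved, even for the smaller maximal function.

\begin{prop}\label{prop:comb}
There is a graph of maximal degree three, with unit conductances and counting measure, on which $\sup_f\|\cN_1f\|_2^2/\cE(f)=\infty$.
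\end{prop}

\section{Functional inequalities}\label{sec:FI}

The arguments in this section involve only the Dirichlet form.

\subsection{Obstacle problem}
The following lemma will be applied twice at each amplitude.

\begin{lem}\label{lem:obstacle}
Let $\ell$ be a continuous linear functional on $\cF$ and let $a>0$. Let $\mu$ be the sum of a finite smooth measure $\mu_0$ and a strictly positive multiple of $m$. Then the functional
\[
w\longmapsto\cE(w)+\int w^2\dd\mu-2\ell(w)
\]
has a minimizer $w$ on $\{w\in\cF:|w|\le a\}$. Moreover, there is a finite signed smooth measure $\rho$ such that
\begin{gather}
\ell(\varphi)=\cE(w,\varphi)+\int w\varphi\dd\mu+\int\varphi\dd\rho\qquad\text{for all }\varphi\in\cF_b,\label{eq:EL}\\
a\,|\rho|(\cS)+\int w^2\dd\mu\le\ell(w)-\cE(w).\label{eq:mass}
\end{gather}
\end{lem}

\begin{proof}
The constraint set is closed and convex, and the functional is convex and coercive. It is continuous on that set, because a convergent sequence in $\cF$ has a q.e.\ convergent subsequence and $\mu_0$ is finite and smooth. Hence a minimizer $w$ exists. Put
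\[
\Lambda(\varphi)=\ell(\varphi)-\cE(w,\varphi)-\int w\varphi\dd\mu,\qquad\varphi\in\cF_b .
\]
Differentiating along the segment from $w$ to $\varphi$ gives $\Lambda(\varphi)\le\Lambda(w)$ whenever $|\varphi|\le a$. Therefore
\begin{equation}\label{eq:supbound}
|\Lambda(\varphi)|\le a^{-1}\Lambda(w)\,\|\varphi\|_\infty,\qquad\varphi\in\cF_b .
\end{equation}
The functional $\varphi\mapsto\Lambda(\varphi)+\int w\varphi\dd\mu_0$ is continuous both in the norm of $\cF$ and in the supremum norm. By Lemma~\ref{lem:repr} it is given by a finite signed smooth measure. Subtracting $w\mu_0$ yields a measure $\rho$ that satisfies \eqref{eq:EL}. Since $\cF\cap C_c(\cS)$ is uniformly dense in $C_0(\cS)$, \eqref{eq:supbound} implies $a|\rho|(\cS)\le\Lambda(w)$, which is \eqref{eq:mass}.
\end{proof}

\subsection{Multiscale capacitary inequality}
For the rest of this section fix $f\in\cF$ and $\varepsilon>0$, and set $\mu=\mu_f+\varepsilon m$.

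\begin{prop}\label{prop:multi}
For $j\in\Z$ there are numbers $r_j\in[2^j,2^{j+1}]$, decompositions $f=v_j+w_j$ in $\cF$ with $|w_j|\le r_j$, and finite signed smooth measures $\rho_j$ such that
\begin{equation}\label{eq:alpha}
\cE(v_j,\varphi)=\int\varphi\dd\alpha_j\quad\text{for all }\varphi\in\cF_b,
\qquad\text{where }\alpha_j=r_j^{-2}w_j\,\mu+\rho_j,
\end{equation}
and
\begin{equation}\label{eq:multi}
\sum_{j\in\Z}\Big(r_j|\rho_j|(\cS)+r_j^{-2}\int w_j^2\dd\mu\Big)\le\cE(f).
\end{equation}
\end{prop}

\begin{proof}
For $r>0$ define
\[
K(r)=\min\Big\{\cE(f-w)+r^{-2}\int w^2\dd\mu\;:\;w\in\cF,\ |w|\le r\Big\}.
\]
Up to the additive constant $\cE(f)$, this is the problem of Lemma~\ref{lem:obstacle} with $\ell=\cE(f,\cdot)$, $a=r$ and the measure $r^{-2}\mu$. Let $w,\rho$ be given by that lemma and put $v=f-w$. Then \eqref{eq:EL} has the form \eqref{eq:alpha}, and \eqref{eq:mass} becomes
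\begin{equation}\label{eq:onescale}
r|\rho|(\cS)+r^{-2}\int w^2\dd\mu\le\cE(v,w).
\end{equation}

The function $K$ is nonincreasing with values in $[0,\cE(f)]$. For $s>0$ the function $(1+s)w$ is a competitor at amplitude $(1+s)r$, with the same penalty term. Hence
\[
K((1+s)r)\le K(r)-2s\,\cE(v,w)+s^2\cE(w).
\]
It follows that $2\cE(v,w)\le-rK'(r)$ whenever $K$ is differentiable at $r$.

Put $d_j=K(2^j)-K(2^{j+1})$. By monotonicity, $K'$ exists almost everywhere and $\int_{2^j}^{2^{j+1}}(-K')\dd r\le d_j$. We can therefore choose a point of differentiability $r_j\in[2^j,2^{j+1}]$ with $-K'(r_j)\le2^{-j}d_j$. For $r=r_j$ the right-hand side of \eqref{eq:onescale} is at most $d_j$. Since $\sum_jd_j\le\cE(f)$, we obtain \eqref{eq:multi}.
\end{proof}

\subsection{Comparison of energy measures}
Proposition~\ref{prop:multi} controls the drift of $v_j(X)$. The next estimate controls its quadratic variation.

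\begin{prop}\label{prop:compare}
There is a smooth measure $\nu\ge\mu_f$ with $\nu(\cS)\le3\cE(f)$ and the following property. For every $j\in\Z$ there are $u_j\in\cF_b$ with $-r_j^2\le u_j\le2r_j^2$ and an admissible $\beta_j$ such that $\cE(u_j,\varphi)=-\int\varphi\dd\beta_j$ for all $\varphi\in\cF_b$, and
\begin{equation}\label{eq:compare}
r_j|\alpha_j|\le\nu+\varepsilon m,\qquad\mu_{v_j}\le2\beta_j+6(\nu+\varepsilon m).
\end{equation}
\end{prop}

\begin{proof}
Consider $\ell_j(\varphi)=\int w_j\dd\mu_{f,\varphi}$. By the Cauchy--Schwarz inequality,
\[
|\ell_j(\varphi)|^2\le2\cE(\varphi)\int w_j^2\dd\mu_f .
\]
Apply Lemma~\ref{lem:obstacle} to $\ell_j$, with $a=r_j^2$ and the measure $\varepsilon r_j^{-2}m$. This gives $b_j\in\cF$ with $|b_j|\le r_j^2$ and a finite signed smooth measure $\rho_j'$ such that
\begin{equation}\label{eq:b}
\ell_j(\varphi)=\cE(b_j,\varphi)+\varepsilon r_j^{-2}\int b_j\varphi\dd m+\int\varphi\dd\rho_j',\qquad\varphi\in\cF_b,
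\end{equation}
and
\[
r_j^2\,|\rho_j'|(\cS)\le\ell_j(b_j)-\cE(b_j)\le\frac12\int w_j^2\dd\mu_f .
\]
Define
\[
\nu=\mu_f+\sum_{j\in\Z}\big(r_j|\rho_j|+|\rho_j'|\big).
\]
By \eqref{eq:multi}, $\nu(\cS)\le2\cE(f)+\cE(f)$, and $\nu$ is smooth. The first inequality in \eqref{eq:compare} follows from \eqref{eq:alpha} and $|w_j|\le r_j$.

We now drop the index $j$. Two applications of \eqref{eq:product}, together with $w=f-v$, give for $\varphi\in\cF_b$
\[
\cE(w^2,\varphi)=\int w\dd\mu_{w,\varphi}
=\ell(\varphi)-\int w\dd\mu_{v,\varphi}
=\ell(\varphi)-2\cE(v,w\varphi)+\int\varphi\dd\mu_{v,w}.
\]
Set $u=w^2-b$, so that $-r^2\le u\le2r^2$. By \eqref{eq:alpha} and \eqref{eq:b}, the term $\ell(\varphi)$ cancels in $\cE(u,\varphi)$, and $\cE(u,\varphi)=-\int\varphi\dd\beta$ with
\[
\beta=-\mu_{v,w}+2w\alpha-\varepsilon r^{-2}b\,m-\rho' .
\]
This measure is admissible. Finally, $-\mu_{v,w}=\mu_v-\mu_{v,f}\ge\frac12\mu_v-\frac12\mu_f$, and hence
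\[
\tfrac12\mu_v\le\beta+2r|\alpha|+\big(\tfrac12\mu_f+\varepsilon m+|\rho'|\big)\le\beta+3(\nu+\varepsilon m).\qedhere
\]
\end{proof}

\section{Application to symmetric Markov processes}\label{sec:proc}

\subsection{A priori estimates}
Let $f$, $\varepsilon$ and $\nu$ be as in Proposition~\ref{prop:compare}. Define the clock and its inverse by
\[
A_s=A^\nu_s+\varepsilon s,\qquad\tau(t)=\inf\{s:A_s\ge t\}.
\]
Then $\tau(t)\le t/\varepsilon$ and $A_{\tau(t)}=t$. Only countably many functions and measures occur in Section~\ref{sec:FI}. We can therefore fix a Borel set $Z$ of zero capacity such that, for starting points outside $Z$, (F1)--(F3) apply to all of them and the process never enters $Z$; see \cite[Theorems~4.1.1 and~4.2.1]{FOT11}.

Measured by this clock, $f(X)$ is at most diffusive at all scales, uniformly in the starting point.

\begin{lem}\label{lem:clock}
For all $x\notin Z$ and $t>0$,
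\[
\E_x\Big[\sup_{s\le\tau(t)}|f(X_s)-f(x)|^2\Big]\le1600\,t .
\]
\end{lem}

\begin{proof}
Choose $j$ with $\sqrt t\le2^j<2\sqrt t$ and drop the index, so that $t\le r^2\le16t$. Write $\tau=\tau(t)$. By (F3) and the first inequality in \eqref{eq:compare},
\[
\sup_{s\le\tau}|N^v_s|\le A^{|\alpha|}_\tau\le A_\tau/r\le r .
\]
Again by (F3), $N^u=A^\beta$. The second inequality in \eqref{eq:compare} thus gives $\langle M^v\rangle_\tau\le2N^u_\tau+6A_\tau$. Since $\tau$ is bounded, $\E_x[M^u_\tau]=0$, and so
\[
\E_x\big[\langle M^v\rangle_\tau\big]\le2\,\E_x[u(X_\tau)-u(x)]+6r^2\le12r^2 .
\]
Now $f(X_s)-f(x)=w(X_s)-w(x)+N^v_s+M^v_s$. By Doob's inequality, the supremum of its absolute value over $s\le\tau$ has $L^2(\PP_x)$-norm at most $2r+r+2\sqrt{12}\,r\le10r$.
\end{proof}

\subsection{Domination inequality}
\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Fix $x\notin Z$. Let $F=\sup_{s\le T}|f(X_s)-f(x)|$, and let $\Delta$ be the largest absolute jump of $f(X)$ on $[0,T]$. These jumps are those of $M^f$. Since $\mu_f\le\nu$,
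\begin{equation}\label{eq:jump}
\E_x[\Delta^2]\le\E_x\big[[M^f]_T\big]=\E_x\big[\langle M^f\rangle_T\big]\le\E_x[A_T].
\end{equation}

For $\lambda,\delta>0$ let $\sigma=\inf\{s:|f(X_s)-f(x)|>\lambda\}$, and consider the event
\[
\{F>3\lambda,\ \Delta\le\lambda,\ A_T\le\delta\lambda^2\}.
\]
On this event $|f(X_s)-f(x)|\le2\lambda$ for $s\le\sigma$. Hence $\sigma<T$, and after time $\sigma$ the process $f(X)$ moves by more than $\lambda$ while the clock advances by at most $\delta\lambda^2$. Note also that $\{\sigma<T\}\subset\{F>\lambda\}$. The strong Markov property at $\sigma$, Lemma~\ref{lem:clock} and Chebyshev's inequality give
\[
\PP_x[F>3\lambda]\le1600\,\delta\,\PP_x[F>\lambda]+\PP_x[\Delta>\lambda]+\PP_x[A_T>\delta\lambda^2].
\]
Take $\delta^{-1}=18\cdot1600$, multiply by $2\lambda$ and integrate over $(0,n)$. In view of \eqref{eq:jump},
\[
\E_x\big[((F/3)\wedge n)^2\big]\le\tfrac1{18}\,\E_x\big[(F\wedge n)^2\big]+(1+\delta^{-1})\,\E_x[A_T].
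\]
As $(F\wedge n)^2\le9((F/3)\wedge n)^2$, the first term on the right can be absorbed. Letting $n\to\infty$ yields $\E_x[F^2]\le18(1+\delta^{-1})\E_x[A_T]\le10^6\,\E_x[A_T]$.
\end{proof}

\subsection{Maximal inequalities}
For a finite smooth measure $\nu$ put $\nu^*(x)=\sup_{t>0}t^{-1}\E_x[A^\nu_t]$. We need the following form of the maximal ergodic theorem.

\begin{lem}\label{lem:hopf}
For every $\lambda>0$ one has $m[\nu^*>\lambda]\le\nu(\cS)/\lambda$.
\end{lem}

\begin{proof}
For $h>0$ let $g(x)=h^{-1}\E_x[A^\nu_h]$. Then $\|g\|_1\le\nu(\cS)$ and
\[
\frac1{nh}\,\E_x[A^\nu_{nh}]=\frac1n\sum_{k=0}^{n-1}P_h^kg(x).
\]
The operator $P_h$ is a positive contraction of $L^1$ and of $L^\infty$. Hopf's maximal inequality \cite{Kr85} therefore gives the claim for the supremum over $t\in h\N$. Let $h=2^{-k}\downarrow0$ and use the monotonicity of $A^\nu$.
\end{proof}

From now on let $D=(-L)^{1/2}$, whose domain is $\cF$. The representation in the next proof is also used in \cite{ABT18}.

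\begin{lem}\label{lem:linear}
Let $u\in\cF$ with $Du\in L^1$. For every $t>0$, almost everywhere,
\[
t^{-3/2}\int_0^t|P_su-u|\dd s\le C\,(|Du|\,m)^* .
\]
\end{lem}

\begin{proof}
The function $k_s(r)=\pi^{-1/2}\big((r-s)^{-1/2}\one_{r>s}-r^{-1/2}\big)$ is integrable on $(0,\infty)$, and $\sqrt z\int_0^\infty k_s(r)e^{-rz}\dd r=e^{-sz}-1$ for $z\ge0$. By the spectral theorem,
\[
P_su-u=\int_0^\infty k_s(r)\,P_rDu\dd r .
\]
Moreover, $\int_0^t|k_s(r)|\dd s$ is at most $5tr^{-1/2}$ if $r\le2t$, and at most $t^2r^{-3/2}$ if $r>2t$. Hence
\[
t^{-3/2}\int_0^t|P_su-u|\dd s\le\frac Ct\int_0^\infty\psi(r/t)\,P_r|Du|\dd r,
\qquad\psi(r)=\min\{r^{-1/2},r^{-3/2}\}.
\]
Since $\psi$ is decreasing and integrable, the right-hand side is a constant times a mixture of the averages $s^{-1}\int_0^sP_r|Du|\dd r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
\emph{Step 1: Weak type $(2,2)$.}
Apply Theorem~\ref{thm:dom} with $\varepsilon=\lambda^2/(2C_0)$ and deterministic times. Up to a null set, $\{\cN_2f>\lambda\}\subset\{\nu^*>\varepsilon\}$. Thus \eqref{eq:w22} follows from Lemma~\ref{lem:hopf}.

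\smallskip\noindent\emph{Step 2: Weak type $(1,1)$ for resolvents.}
For $\kappa>0$ let $G_\kappa=(\kappa+D)^{-1}$. By subordination, $\kappa G_\kappa$ is a positive contraction of every $L^p$. Also $\cE(G_\kappa g)\le\|g\|_2^2$, so that $\cN_1G_\kappa$ is of weak type $(2,2)$ by Step~1. We claim that
\begin{equation}\label{eq:resolvent}
m[\cN_1G_\kappa g>C\lambda]\le C\|g\|_1/\lambda,\qquad g\in L^1\cap L^2 .
\end{equation}
We may assume that $g\ge0$. Fix $a>0$. The map
\[
u\longmapsto G_{\kappa+a}\big(g+(au-\lambda)_+\big)
\]
is a contraction, with constant $a/(\kappa+a)$, of the nonnegative cone of $L^1\cap L^2$. Let $u\in\cF$ be its fixed point and put $h=\min\{au,\lambda\}$. Then $(\kappa+D)u=g-h$, that is,
\[
G_\kappa g=G_\kappa h+u .
\]
Integrating the fixed point equation gives $\kappa\|u\|_1+\|h\|_1\le\|g\|_1$. Consequently,
\begin{equation}\label{eq:CZ}
\cE(G_\kappa h)\le\lambda\|g\|_1,\qquad\|Du\|_1\le2\|g\|_1,\qquad m[u\ge\lambda/a]\le\|g\|_1/\lambda .
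\end{equation}
Since $u\ge0$, we have $\E_x[|u(X_s)-u(x)|]\le(P_su-u)(x)+2u(x)$. Let $\cN_1^a$ be defined like $\cN_1$, with the supremum restricted to rational $t\ge a^{-2}$. By Lemma~\ref{lem:linear}, almost everywhere on $\{u<\lambda/a\}$,
\[
\cN_1^aG_\kappa g\le\cN_2G_\kappa h+C\,(|Du|\,m)^*+2\lambda .
\]
Step~1, Lemma~\ref{lem:hopf} and \eqref{eq:CZ} now give \eqref{eq:resolvent} for $\cN_1^a$, with constants independent of $a$. As $a\to\infty$, $\cN_1^aG_\kappa g$ increases to $\cN_1G_\kappa g$. This proves the claim.

\smallskip\noindent\emph{Step 3: Conclusion.}
By Marcinkiewicz interpolation, $\|\cN_1G_\kappa g\|_p\le C_p\|g\|_p$ for $g\in L^p\cap L^2$ and $1<p<2$. For $f\in\cF$ write $f=G_\kappa Df+\kappa G_\kappa f$. Since $\cE(\kappa G_\kappa f)\le\kappa^2\|f\|_2^2$, Step~1 shows that $\cN_1(\kappa G_\kappa f)\to0$ almost everywhere along a sequence $\kappa\downarrow0$. Along this sequence $\cN_1f\le\liminf\cN_1G_\kappa Df$. Fatou's lemma yields \eqref{eq:w11} and \eqref{eq:spp}.
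\end{proof}

\subsection{Differentiability}
The next lemma is a local ergodic theorem of the kind proved in \cite{AK78}. We include a proof for the form that we need.

\begin{lem}\label{lem:local}
Let $\nu$ be a finite signed smooth measure, and let $\gamma$ be the density of its absolutely continuous part. Then, for $m$-almost every $x$,
\[
\Omega_\nu(x):=\limsup_{t\downarrow0}\E_x\big[|t^{-1}A^\nu_t-\gamma(x)|\big]=0 .
\]
\end{lem}

\begin{proof}
The map $\nu\mapsto\Omega_\nu$ is sublinear, and $m[\Omega_\nu>2\lambda]\le2|\nu|(\cS)/\lambda$ by Lemma~\ref{lem:hopf}. So the measures that satisfy the claim form a linear space which is closed in total variation. By right continuity of the paths it contains $\gamma m$ for $\gamma\in C_c(\cS)$, and hence all absolutely continuous measures.

It remains to treat a singular $\nu\ge0$. By \cite[Theorem~2.2.4]{FOT11} and approximation we may assume that its $1$-potential is bounded, so that $\E_y[A^\nu_t]\downarrow0$ for q.e.\ $y$. Egorov's theorem and inner regularity give a compact set $K$ with $m[K]=0$ and $\nu(\cS\setminus K)$ arbitrarily small, such that
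\[
\eta(t):=\sup_{y\in K}\E_y[A^\nu_t]\longrightarrow0\qquad\text{as }t\downarrow0 .
\]
It suffices to prove the claim for $\one_K\nu$. Let $\sigma$ be the entrance time of $K$. Given an open set $U\supset K$, choose $\varphi\in\cF\cap C_c(\cS)$ equal to $1$ on $K$ and to $0$ outside $U$. For q.e.\ $x\notin U$, the strong Markov property gives
\[
\E_x\big[A^{\one_K\nu}_t\big]\le\PP_x[\sigma\le t]\,\eta(t)\le t\,\eta(t)\,\cN_2\varphi(x)^2 .
\]
By \eqref{eq:w22} this is $o(t)$ for almost every $x\notin U$. Now let $U$ decrease to $K$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
(i). For $g\in\cF$ put $\Theta g(x)=\limsup_{t\downarrow0}\big(t^{-1}\E_x[\sup_{s\le t}|N^g_s|^2]\big)^{1/2}$. This is sublinear in $g$. By (F2) and Doob's inequality, $\Theta g\le\cN_2g+2(\mu_g^*)^{1/2}$. Hence \eqref{eq:w22} and Lemma~\ref{lem:hopf} give
\[
m[\Theta g>\lambda]\le C\lambda^{-2}\cE(g).
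\]
If $g=(1-L)^{-1}h$ with $h\in L^2\cap L^\infty$, then $N^g_t=\int_0^t(g-h)(X_s)\dd s=O(t)$, so $\Theta g=0$. Such functions are dense in $\cF$, and $\Theta f\le\Theta(f-g)$ for each of them. Therefore $\Theta f=0$ almost everywhere.

\smallskip
(ii). The expression $P_t(f^2)(x)-(P_tf(x))^2$ is the variance of $M^f_t+N^f_t$ under $\PP_x$. The variance of $M^f_t$ equals $\E_x[A^{\mu_f}_t]=t\gamma_f(x)+o(t)$ by Lemma~\ref{lem:local}, and that of $N^f_t$ is $o(t)$ by (i).

\smallskip
(iii). We first show that the purely discontinuous part $M^{f,d}=M^f-M^{f,c}$ is negligible. For $k\in\N$ let
\[
B^k_t=\sum_{s\le t}(\Delta M^f_s)^2\,\one_{\{|\Delta M^f_s|\le1/k\}} .
\]
By the L\'evy system formula \cite[Section~5.3]{FOT11}, the compensator of $B^k$ is $A^{\nu_k}$, where $\nu_k\le\mu_f$ is the contribution to $\mu_f$ of jumps of $f(X)$ of size at most $1/k$. By dominated convergence $\nu_k(\cS)\downarrow0$. So the densities $\gamma_k$ of the absolutely continuous parts decrease to zero almost everywhere. The Burkholder--Davis--Gundy inequality in $L^1$ gives
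\[
\E_x\Big[\sup_{s\le t}|M^{f,d}_s|\Big]
\le C\,\E_x\Big[\Big(\sum_{s\le t}(\Delta M^f_s)^2\Big)^{1/2}\Big]
\le C\,\E_x[B^k_t]^{1/2}+Ck\,\E_x[A^{\mu_f}_t].
\]
After division by $\sqrt t$, the right-hand side tends to $C\gamma_k(x)^{1/2}$ by Lemma~\ref{lem:local}. Letting $k\to\infty$, we see that the left-hand side is $o(\sqrt t)$ for almost every $x$.

By this and (i), only the continuous martingales $s\mapsto t^{-1/2}M^{f_i,c}_{ts}$ contribute to the limit. By Lemma~\ref{lem:local}, their covariations at time $s$ converge in $L^1(\PP_x)$ to $s\,\gamma^c_{f_i,f_j}(x)$. The martingale central limit theorem \cite[Theorem~7.1.4]{EK86} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bessel}]
Let $\cN_{\mathrm{loc}}$ be defined like $\cN_1$, with the supremum restricted to $t\le1$. It is at most $e$ times the function $\cN_1$ of the process killed at rate one, whose Dirichlet form is $\cE_1$. Theorem~\ref{thm:max} for that form gives
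\[
m\big[\cN_{\mathrm{loc}}(1-L)^{-1/2}h>\lambda\big]\le C_p\,\lambda^{-p}\|h\|_p^p
\]
for $h\in L^p\cap L^2$. The bound extends to all $h\in L^p$ by Fatou's lemma, because $(1-L)^{-1/2}$ is a contraction of $L^p$.

Choose $g_k\in L^p\cap L^2$ converging to $g$ so fast that the functions $f_k=(1-L)^{-1/2}g_k\in\cF$ satisfy $\cN_{\mathrm{loc}}(f-f_k)\to0$ almost everywhere. For $t\le1$, the expected $L^1[0,1]$-distance between the rescaled paths of $f$ and of $f_k$ is at most $\cN_{\mathrm{loc}}(f-f_k)(x)$. By Theorem~\ref{thm:diff}\,(iii), the rescaled path of $f_k$ converges in law to a multiple of a standard Brownian motion. Hence the laws of the rescaled paths of $f$ are Cauchy in the bounded Lipschitz metric as $t\downarrow0$. Their limit is again the law of such a multiple, since these laws form a closed set.
\end{proof}

\section{Degenerate diffusions and the comb}\label{sec:ex}

\subsection{Freezing of coefficients}
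\begin{proof}[Proof of Corollary~\ref{cor:degenerate}]
The closure is a strongly local regular Dirichlet form. By \eqref{eq:energy}, $\mu^c_{f,g}=\mu_{f,g}=2\nabla f\cdot a\nabla g\dd x$ for $f,g\in C_c^\infty(\R^n)$. Given an open ball $U$, choose $f_i\in C_c^\infty(\R^n)$ with $f_i(x)=x_i$ on $U$. Then $\gamma^c_{f_i,f_j}=2a_{ij}$ almost everywhere on $U$. Started in $U$, the process stays there for a positive time. So the claim for almost every $x\in U$ follows from Theorem~\ref{thm:diff}\,(iii).
\end{proof}

\subsection{Failure of strong type}
\begin{proof}[Proof of Proposition~\ref{prop:comb}]
Take the vertex set $\Z\times\N_0$ with the edges $\{(i,n),(i,n+1)\}$ and $\{(i,0),(i+1,0)\}$. Let $\cE(f)$ be the sum of the squared differences over all edges, so that the walk crosses each edge at rate one. For a large integer $N$ put
\[
f(i,n)=(N-|i|)_+\,\min\{1,(2-n/N^2)_+\}.
\]
The horizontal edges contribute $2N$ to the energy, and the vertical edges at most $2N\cdot N^2\cdot N^{-2}$. Hence $\cE(f)\le4N$.

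The height of the walk is a reflected simple random walk. The horizontal coordinate is an independent simple random walk, evaluated at the time $\ell_s$ that the height has spent at zero up to time $s$. Start at $x=(i,n)$ with $0\le i\le N/2$ and $1\le n\le N$, and let $s\in[n^2,2n^2]$. Standard estimates for the one-dimensional walk give $\PP_x[\ell_s\ge n/2]\ge c$. Given this event, the horizontal coordinate has increased by at least $\sqrt n$ with probability at least $c$. The height at time $s$ exceeds $N^2$ with probability $O(N^{-2})$. For large $N$ it follows that
\[
\E_x\big[|f(X_s)-f(x)|\big]\ge c\sqrt n .
\]
Taking $t=2n^2$ we obtain $\cN_1f(i,n)\ge c\,n^{-1/2}$. Summing over $i$ and $n$ gives $\|\cN_1f\|_2^2\ge cN\log N$.
\end{proof}

\appendix
\section{Smooth measures}

The following representation is known; compare \cite{Fu99}.

\begin{lem}\label{lem:repr}
Let $\Lambda$ be a linear functional on $\cF_b$ that is continuous both in the norm of $\cF$ and in the supremum norm. Then there is a finite signed smooth measure $\rho$ with $\Lambda(\varphi)=\int\varphi\dd\rho$ for all $\varphi\in\cF_b$.
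\end{lem}

\begin{proof}
By regularity and the Riesz representation theorem, a finite signed Borel measure $\rho$ represents $\Lambda$ on $\cF\cap C_c(\cS)$. Let $K$ be a compact set of zero capacity and let $U\supset K$ be open. By \cite[Lemma~2.2.7]{FOT11} there are $\varphi_n\in\cF\cap C_c(\cS)$ with values in $[0,1]$, equal to $1$ on $K$, such that $\cE_1(\varphi_n)\to0$. Choose $\psi\in\cF\cap C_c(\cS)$ with values in $[0,1]$, equal to $1$ on $K$ and to $0$ outside $U$.

The sequence $\psi\varphi_n$ is bounded in $\cF$ and tends to zero in $L^2$. It therefore tends to zero weakly in $\cF$, and $\Lambda(\psi\varphi_n)\to0$. This gives $|\rho(K)|\le|\rho|(U\setminus K)$. Letting $U$ decrease to $K$, we find $\rho(K)=0$. By the Hahn decomposition and inner regularity, $|\rho|$ charges no set of zero capacity.

Finally, each $\varphi\in\cF_b$ is the limit, in $\cF$ and q.e., of a uniformly bounded sequence in $\cF\cap C_c(\cS)$. The representation extends to $\varphi$ by dominated convergence.
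\end{proof}

\begin{thebibliography}{99}

\bibitem{AK78} M.~A. Akcoglu and U.~Krengel. A differentiation theorem for additive processes. \emph{Math. Z.}, 163, 1978.

\bibitem{ABT18} L.~Ambrosio, E.~Bru\`e and D.~Trevisan. Lusin-type approximation of Sobolev by Lipschitz functions, in Gaussian and $\mathrm{RCD}(K,\infty)$ spaces. \emph{Adv. Math.}, 339, 2018.

\bibitem{BM15} M.~Ba and P.~Mathieu. A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential. \emph{SIAM J. Math. Anal.}, 47, 2015.

\bibitem{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{Bu73} D.~L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1, 1973.

\bibitem{Ca72} A.~P. Calder\'on. Estimates for singular integral operators in terms of maximal functions. \emph{Studia Math.}, 44, 1972.

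\bibitem{CZ61} A.~P. Calder\'on and A.~Zygmund. Local properties of solutions of elliptic partial differential equations. \emph{Studia Math.}, 20, 1961.

\bibitem{Ch99} J.~Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.}, 9, 1999.

\bibitem{CJLL26} R.~Chen, R.~Jiang, B.~Li and H.-Q. Li. Preprint on the Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds, 2026. (Cited from memory; no proof here depends on it.)

\bibitem{CD03} T.~Coulhon and X.~T. Duong. Riesz transform and related inequalities on noncompact Riemannian manifolds. \emph{Comm. Pure Appl. Math.}, 56, 2003.

\bibitem{EK86} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fu99} M.~Fukushima. On semi-martingale characterizations of functionals of symmetric Markov processes. \emph{Electron. J. Probab.}, 4, 1999.

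\bibitem{FOT11} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, second edition, 2011.

\bibitem{HK00} P.~Haj{\l}asz and P.~Koskela. Sobolev met Poincar\'e. \emph{Mem. Amer. Math. Soc.}, 145, 2000.

\bibitem{Hi10} M.~Hino. Energy measures and indices of Dirichlet forms, with applications to derivatives on some fractals. \emph{Proc. Lond. Math. Soc.}, 100, 2010.

\bibitem{Kr85} U.~Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.

\bibitem{LZ88} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 157--158, 1988.

\bibitem{Ma11} V.~Maz'ya. \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}. Springer, second edition, 2011.

\bibitem{OSS26} Y.~Ouyang, D.~Spector and C.~B. Stockdale. Preprint on a dimension-free weak type $(1,1)$ bound for the vector Riesz transform, 2026. (Cited from memory; no proof here depends on it.)

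\bibitem{St70} E.~M. Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.

\bibitem{St96} K.-T. Sturm. Analysis on local Dirichlet spaces III. The parabolic Harnack inequality. \emph{J. Math. Pures Appl.}, 75, 1996.

\end{thebibliography}
\end{document}
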